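\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\epsilon}
\newcommand{\nn}{\mathbf n}

\begin{document}

\title[Eyring's formula from Newton's equations]{Eyring's rate formula from Newton's equations for a molecule in an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive first-order chemical kinetics from a deterministic mechanical system, in which a molecule with a multi-well potential collides elastically with an infinite ideal gas. The masses and the density of the gas are fixed, and all recollisions are retained. As the temperature tends to zero, the well occupied by the molecule is asymptotically a Markov chain with Arrhenius time scales. Its prefactors are those of Eyring's transition state theory, up to an error exponentially small in the density. For a one-dimensional double well we find their exact limit at every density.
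\end{abstract}

\maketitle

\section{Introduction}

This paper studies the mechanical system
\begin{equation}\label{newton}
\begin{cases}
\dot q=p\,,\quad \dot p=-D\Phi(q)\,,\quad \dot y_k=v_k\,,\quad \dot v_k=0 & \text{between collisions}\,,\\
\text{elastic collision} & \text{when } y_k\in\partial\mc B(q)\,.
\end{cases}
\end{equation}
Here $q\in\R^d$ is the conformation of a molecule, $\Phi$ is a potential with several wells, and $\mc B(q)\subset\R^3$ is the body that the molecule occupies. The points $(y_k,v_k)$ are the particles of an ideal gas of density $\rho$ and temperature $\ep$. A passage from one well to another is a chemical reaction. Only the initial condition is random.

We ask whether the laws of chemical kinetics follow from \eqref{newton} as $\ep\to0$. These laws say that lifetimes are exponentially distributed, that their means are of order $e^{\text{barrier}/\ep}$, and that at high pressure the prefactor is given by Eyring's formula \cite{E,HTB}. Theorem \ref{main} establishes all three statements.

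The rigorous theory of reaction rates has mostly followed Kramers \cite{K} in replacing the environment by a Markovian noise. For the overdamped diffusion, sharp rates were obtained in \cite{BEGK}. The passage from the Kramers-Smoluchowski equation to linear reaction-diffusion systems was carried out in \cite{PSV,ET}, and by Seo and Tabrizian \cite{ST} for non-symmetric potentials with many wells in any dimension. Sharp rates are also known for Langevin dynamics with inertia \cite{HHS,LRS} and for linear Boltzmann equations \cite{N}; see \cite{NG} for non-Gibbsian diffusions. In all these works the loss of memory in the environment is an assumption. The classical derivations of such noise from collisions \cite{H,DGL} send the mass ratio to zero on a bounded time interval. They do not apply to a fixed gas over the exponentially long times on which reactions occur.

Two lines of work are closer to the present one. Goldstein, Lebowitz and Ravishankar \cite{GLR} represented a confined system in an ideal gas as a Markov process, and proved approach to equilibrium for several models at fixed temperature. We use their representation. Transition state theory computes the equilibrium frequency with which a Hamiltonian system crosses a dividing surface; see \cite{TV,NV,BL}, and \cite{AV} for a bath of oscillators. This frequency is only an upper bound for the frequency of reactions, and it does not determine the law of the lifetimes. The main task here is to control what happens between crossings.

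The proof uses the particles that the molecule ejects. At low temperature the gas is slow, so a molecule that has just crossed a barrier sends off a particle far above thermal speed. In equilibrium such an emission is very unlikely, and it is independent of the future of the molecule. This independence lets us transfer equilibrium estimates to the rare trajectories that have just reacted. It also shows that an excited molecule cools, with no ergodic hypothesis on its internal motion.

The result concerns the reaction terms of the system in \cite{ST}. The molecule is anchored, and we do not derive the spatial diffusion.

Section \ref{s2} describes the model and states the theorem, and Section \ref{s3} collects preliminary estimates. Section \ref{s4} follows the system just after a crossing. In Section \ref{s5} we construct regeneration times, and in Section \ref{s6} we prove the theorem.

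\section{Model and Main Result}\label{s2}

\subsection{Potential $\Phi$}

Let $\Phi:\R^d\to\R$ be smooth, with $\Phi\to\infty$ at infinity and $e^{-\Phi}$ integrable. Fix $H\in\R$ such that $\{\Phi\le H\}$ is connected and $\{\Phi<H\}$ has components $\mc W_1,\dots,\mc W_K$, with $K\ge2$. We assume that $\mc W_i$ contains exactly one critical point $z_i$, a non-degenerate minimum, and we put $h_i=\Phi(z_i)$. The depths $H-h_i$ need not be equal.

We also assume that each critical point $\sigma$ at height $H$ is a non-degenerate saddle of index one, on the boundary of two different wells. Let $-\lambda_\sigma$ be the negative eigenvalue of $D^2\Phi(\sigma)$, with unit eigenvector $e_\sigma$. Let $\mc S_{i,j}$ be the set of saddles between $\mc W_i$ and $\mc W_j$. Define
\begin{equation}\label{eyring}
\mu_i=\frac1{\sqrt{\det D^2\Phi(z_i)}}\,,\qquad
\kappa_\sigma=\frac{\sqrt{\lambda_\sigma}}{2\pi\sqrt{-\det D^2\Phi(\sigma)}}\,,\qquad
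r_{i,j}=\frac1{\mu_i}\sum_{\sigma\in\mc S_{i,j}}\kappa_\sigma\,,
\end{equation}
and $\theta_i=e^{(H-h_i)/\ep}$. Eyring's formula for the rate from $\mc W_i$ to $\mc W_j$ is $r_{i,j}/\theta_i$.

Fix a small $\eta>0$, so that $\{\Phi\le H+\eta\}$ contains no further critical point. Let $\Sigma_\sigma$ be the component of $\sigma$ in $\{(q-\sigma)\cdot e_\sigma=0,\ \Phi\le H+\eta\}$. The \emph{dividing surface} is
\[
\Sigma=\{\Phi=H+\eta\}\cup\bigcup_\sigma\Sigma_\sigma\,.
\]
We have $\Phi\ge H$ on $\Sigma$. The complement of $\Sigma$ consists of $\Omega_0=\{\Phi>H+\eta\}$ and disjoint connected open sets $\Omega_i\supset\mc W_i$, $1\le i\le K$.

\subsection{The molecule and the gas}

The energy of the molecule is $\mc E=|p|^2/2+\Phi(q)$. Its body is
\[
\mc B(q)=\{s\omega:\ \omega\in S^2,\ 0\le s\le\varrho(q,\omega)\}\,,
\]
where $\varrho$ is smooth with bounded first derivatives. At $y=\varrho(q,\omega)\omega$, let $\nn$ be the outer unit normal and put $b=(\omega\cdot\nn)D_q\varrho\in\R^d$. Then $b\cdot p$ is the normal velocity of the surface at $y$. Gas particles have mass $m$. The elastic collision in \eqref{newton} is
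\begin{equation}\label{coll}
v'=v+\frac Jm\,\nn\,,\qquad p'=p-Jb\,,\qquad J=\frac{2m\,(b\cdot p-v\cdot\nn)}{1+m|b|^2}>0\,.
\end{equation}
We make three assumptions.
\begin{enumerate}
\item[(B1)] The bodies $\mc B(q)$ are convex and have the same volume, and there are constants with $0<R_0\le\varrho\le R-1$.
\item[(B2)] Every internal motion moves the surface. Precisely, there are $\alpha\in(0,1]$ and $C$ such that $\operatorname{area}\{y\in\partial\mc B(q):|b\cdot e|\le s\}\le Cs^\alpha$ whenever $\Phi(q)\le H+\eta$, $|e|=1$ and $s>0$.
\item[(B3)] The gas is light: $20\,d\,m\,b_*^2\le1$, where $b_*=\sup|b|$.
\end{enumerate}
One example is the Rayleigh gas, in which $\mc B(q)$ is a ball of radius $a$ and unit mass centered at $q\in\R^3$. The assumptions hold if $\{\Phi\le H\}\subset\{|q|<a\}$ and $m\le1/60$, once the displacement of the center is cut off outside a neighborhood of $\{\Phi\le H\}$. For arbitrary $d$, one can deform a ball by $d$ non-constant spherical harmonics of small amplitude and normalize the volume.

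Let $M_\ep(v)=(m/2\pi\ep)^{3/2}e^{-m|v|^2/2\ep}$. Under the equilibrium measure $\PP$, the pair $(q,p)$ has density $g_\ep\propto e^{-\mc E/\ep}$. Given $(q,p)$, the gas is a Poisson process of intensity $\rho M_\ep(v)\,dy\,dv$ on $\{y\notin\mc B(q)\}$. The dynamics is defined almost surely and preserves $\PP$ (Lemma \ref{basic}).

\subsection{The associated Markov chain}

The chemical state $X_t$ is the index of the set $\Omega_i$ that contained $q$ at the last collision up to time $t$. When $\mc E<H$, it is simply the index of the well containing $q(t)$. Let $X^{(0)},X^{(1)},\dots$ be the successive values of $X$ from time $0$ on, and let $S_0,S_1,\dots$ be the times spent in them. Let $\varphi_{i,j}$ be the mean number of jumps of $X$ from $i$ to $j$ per unit time under $\PP$, and set
\[
r^\ep_{i,j}=\frac{\theta_i\,\varphi_{i,j}}{\PP(q\in\mc W_i)}\,,\qquad 1\le i\ne j\le K\,.
\]

\begin{theorem}\label{main}
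Fix $\rho>0$.
\begin{enumerate}
\item There are $c,C>0$, independent of $\rho$, such that
\[
(1-e^{-c\rho})^2\,r_{i,j}\;\le\;\liminf_{\ep\to0}r^\ep_{i,j}\;\le\;\limsup_{\ep\to0}r^\ep_{i,j}\;\le\;r_{i,j}+Ce^{-c\rho}\,.
\]
\item Let the initial law have a density $u^\ep(q,p)$, bounded uniformly in $\ep$, with respect to $\PP(\,\cdot\,|\,q\in\mc W_i)$. Along any sequence $\ep\to0$ for which $r^\ep$ has a limit $\bar r$, the sequence
\[
\big(X^{(k)},\,S_k/\theta_{X^{(k)}}\big)_{k\ge0}
\]
converges in law to the successive states and holding times of the Markov chain on $\{1,\dots,K\}$ with rates $\bar r$, started at $i$.
\item If $d=1$ and $K=2$, let $\sigma$ be the saddle and $A_i=\bigcup_{q\in\mc W_i}\mc B(q)\setminus\mc B(\sigma)$. Then
\[
\lim_{\ep\to0}r^\ep_{i,j}=\big(1-e^{-\rho|A_1|}-e^{-\rho|A_2|}+e^{-\rho|A_1\cup A_2|}\big)\,r_{i,j}\,.
\]
\end{enumerate}
\end{theorem}

For wells of equal depth, as in \cite{ST}, we obtain the rate equations.

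\begin{cor}\label{kin}
Suppose that $h_1=\dots=h_K$, and write $\theta=\theta_i$. Let the initial law have a uniformly bounded density $u^\ep(q,p)$ with respect to $\PP$, and suppose that it gives $\{q\in\mc W_i\}$ a mass tending to $\alpha^0_i$. Let $\alpha^\ep$ solve
\[
\frac{d\alpha^\ep_i}{dt}=\sum_{j\ne i}\big(r^\ep_{j,i}\alpha^\ep_j-r^\ep_{i,j}\alpha^\ep_i\big)\,,\qquad\alpha_i^\ep(0)=\alpha_i^0\,.
\]
Then, for each $t\ge0$, the difference between the law of $q(\theta t)$ and $\sum_i\alpha^\ep_i(t)\delta_{z_i}$ tends weakly to zero. If $\ep\to0$ and then $\rho\to\infty$, the coefficients tend to Eyring's constants $r_{i,j}$.
\end{cor}

\begin{rem}
The constant $\kappa_\sigma$ contains $\sqrt{\lambda_\sigma}$ where the Kramers constant of \cite{ST} contains $\lambda_\sigma$, and no friction coefficient appears. Part (3) shows that the error in part (1) cannot be removed in general. When $d\ge2$ we do not prove that $r^\ep$ converges at fixed $\rho$. However, \eqref{flight} below expresses $r^\ep$ through the motion of the isolated molecule and of free particles alone.
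\end{rem}

\section{Preliminary Estimates}\label{s3}

From now on, constants $c,C>0$ may depend on $\rho$ but not on $\ep$. ``With high probability'' means with probability tending to one as $\ep\to0$. Put
\[
T=\ep^{-1/2}\,,\qquad L=\log(1/\ep)\,,\qquad f=\frac{(2\pi\ep)^{d/2}e^{-H/\ep}}{\int e^{-\Phi/\ep}\,dq}\,.
\]
The multiples of $T$ are called \emph{grid times}, and the intervals between them are called \emph{steps}. The \emph{frequency} of a random family of times, stationary under the shift by $T$, is its mean number per unit time.

A \emph{line} is a free trajectory $t\mapsto y+tv$. Lines carry the measure $\gamma=\rho M_\ep(v)\,dy\,dv$. In the \emph{scaled variables} $t/T$ and $w=v/\sqrt\ep$, this measure does not depend on $\ep$.

Let $\mc O=\{|y|<R\}$. Let $Z_t$ consist of $(q,p)$ and the particles in $\mc O$ at time $t$. We say that $Z_t$ is \emph{empty} if there are no such particles, and we then identify it with $(q,p)$. A particle that leaves $\mc O$ never returns. The \emph{output} before $t$ is the set of lines on which particles left $\mc O$ before $t$. The \emph{input} after $t$ is the set of lines on which they enter after $t$.

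The following facts are standard, and a proof is given in the Appendix.

\begin{lem}\label{basic}
\begin{enumerate}
\item Almost surely the dynamics is defined for all times, with finitely many collisions in bounded intervals. It preserves $\PP$.
\item The output before $t$, the state $Z_t$, and the input after $t$ are independent. The first and last are Poisson processes with intensity $\gamma$ on the corresponding sets of lines. In particular $Z$ is a stationary Markov process.
\item The crossings of $\Sigma$ at which the configuration lies in a set $A$ have frequency $\int_\Sigma\int|p\cdot e|\,g_\ep\,\PP(A\,|\,q,p)\,dp\,dS$, where $e$ is the unit normal to $\Sigma$. The collisions with incoming $(q,p)\in A'$ have frequency at most $C\int_{A'}(|p|+\sqrt\ep)\,g_\ep$.
\end{enumerate}
\end{lem}

Let $f_\Sigma$ be the frequency of all crossings of $\Sigma$. Let $\pi$ be the law of the configuration at a crossing, that is, the first measure in (3) divided by $f_\Sigma$. Under $\pi$ the gas is still Poisson outside $\mc B(q)$, given $(q,p)$.

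For $r>0$ let
\[
\mc A(r)=\{(q,p):\ \Phi(q)\le H+\eta,\ |p|+|D\Phi(q)|\ge r\}\,.
\]
By non-degeneracy, a point with $\Phi(q)\le H+\eta$ that is not in $\mc A(r)$ lies within $C_0r$ of some $(z_i,0)$ or $(\sigma,0)$. We use two pairs of scales:
\[
r_k=Y_k\sqrt\ep\,,\qquad s_k=Y_k^{\alpha/4}\sqrt\ep\,,\qquad\text{where } Y_1=\ep^{-1/(10d)}\ \text{ and }\ Y_2=L\,.
\]

\begin{lem}\label{laplace}
\begin{enumerate}
\item We have $\PP(q\in\mc W_i)=(\mu_i+o(1))\theta_if$. The same holds for $\PP(q\in\Omega_i)$ and $\PP(X_0=i)$. Moreover, $\PP(\mc E\ge H-L^3\ep)\le e^{CL^3}f$.
\item The crossings of $\Sigma_\sigma$ in each direction have frequency $(\kappa_\sigma+o(1))f$, and those of $\{\Phi=H+\eta\}$ have frequency $o(f)$. Under $\pi$ conditioned on $\Sigma_\sigma$, the vector $(q-\sigma,p)/\sqrt\ep$ is tight, and $|p\cdot e_\sigma|/\sqrt\ep$ has density $se^{-s^2/2}$ on $(0,\infty)$.
\item The collisions with incoming $(q,p)\notin\mc A(r_1)$ and $\mc E\ge H$ have frequency $o(f)$.
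\end{enumerate}
\end{lem}

\begin{proof}
We have $g_\ep=(2\pi\ep)^{-d}f\,e^{(H-\mc E)/\ep}$. Since $e^{-\mc E}$ is integrable, this gives the bound on $\PP(\mc E\ge H-L^3\ep)$. The three events in (1) coincide on $\{\mc E<H\}$. The rest of (1) and (2) follows from Laplace's method and Lemma \ref{basic}(3).

In (3), the region $\Phi>H+\eta$ contributes $o(f)$. The remaining points are within $C_0r_1$ of some $(\sigma,0)$. They contribute at most $Cr_1^{2d+1}\ep^{-d}f\le C\ep^{1/5}f$.
\end{proof}

The next lemma controls recollisions.

\begin{lem}\label{mono}
Let $(y,v)$ be a gas particle, and let $c_1=R_0/(4R)$.
\begin{enumerate}
\item If a point $x$ lies in the interior of $\mc B(q(t))$ throughout a time interval, then $\frac d{dt}|y-x|$ is non-decreasing on that interval.
\item On any interval that the particle spends in $\mc O$,
\[
\int|v|^2\,dt+R_0\sum|v'-v|\;\le\;2R\,\sup|v|\,,
\]
where the sum is over its collisions.
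\item If $b\cdot p>s$ and $|v|\le c_1s$ just before a collision, then $\frac d{dt}|y|\ge c_1s$ at all later times. In particular the particle keeps a speed at least $c_1s$, and it leaves $\mc O$ within time $R/(c_1s)$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $|y-x|$ is convex along free motion. At a collision, $(y-x)\cdot\nn\ge0$ by convexity of the body. This proves (1).

The quantity $y\cdot v$ has derivative $|v|^2$ between collisions. It jumps by $(J/m)\,y\cdot\nn\ge R_0|v'-v|$. This proves (2).

In (3) we have $J/m\ge b\cdot p-v\cdot\nn\ge3s/4$. The radial velocity after the collision is therefore at least $3sR_0/(4R)-c_1s\ge c_1s$. Now apply (1) with $x=0$.
\end{proof}

We next show that a moving molecule rarely meets a particle at a place where its surface is slow.

\begin{lem}\label{weak}
Let $\Lambda\ge1$ and $k\in\{1,2\}$. Let $(q,p)$ solve $\dot q=p$, $\dot p=-D\Phi(q)$ on $[0,\Lambda T]$, except for finitely many jumps of $p$ of total size $\mc I$. Consider the lines that enter $\mc B(q(t))$ at a time when $(q,p)\in\mc A(r_k)$, and at a point where $b\cdot p\le s_k$. For small $\ep$, their $\gamma$-measure is at most $C\Lambda(1+\mc I)\,Y_k^{-\alpha/8}$.
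\end{lem}

\begin{proof}
Drop the index $k$. Put $a=\sqrt{rs}$, so that $a/r=s/a\le Y^{-3/8}$. Let $\mc T$ be the set of times at which $(q,p)\in\mc A(r)$ and $|p|<a$. We first bound $|\mc T|$.

Cut $[0,\Lambda T]$ into intervals of a small fixed length $t_0\le1$. Let $t<t'$ be points of $\mc T$ in one of them, and let $\mc I_0$ be the total size of the jumps in it. Put $G=|D\Phi(q(t))|$, so that $a\le r/2\le G\le C$. If $\mc I_0\ge G$, then $t'-t\le\mc I_0/G$. Otherwise, for $t_0$ small, a continuity argument gives $|p|\le3G$ and $|D\Phi(q)-D\Phi(q(t))|\le G/2$ on $[t,t']$. Hence
\[
2a\ge|p(t')-p(t)|\ge G(t'-t)/2-\mc I_0\,.
\]
In both cases $t'-t\le4(2a+\mc I_0)/r$. Summing over the intervals and using $aT\ge1$, we obtain
\[
|\mc T|\le C(a\Lambda T+\mc I)/r\le C\Lambda T(1+\mc I)\,Y^{-3/8}\,.
\]

Lines enter the body at the rate $\rho\int(b\cdot p-v\cdot\nn)_+M_\ep(v)\,dv$ per unit area and time. Where $b\cdot p<-s$, this rate is at most $C\sqrt\ep\,e^{-ms^2/2\ep}$, and the total contribution is at most $C\Lambda e^{-cY^{\alpha/2}}$. Where $|b\cdot p|\le s$, the rate is at most $Cs$. At times when $|p|\ge a$, the latter part of the surface has area at most $C(s/a)^\alpha$ by (B2). Its total contribution is therefore at most
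\[
Cs\big(|\mc T|+\Lambda T\,Y^{-3\alpha/8}\big)\,.
\]
Since $sT=Y^{\alpha/4}$, the lemma follows.
\end{proof}

\section{Deactivation after a Crossing}\label{s4}

A \emph{flight} is the interval between two consecutive collisions. It is \emph{reactive} if $q$ crosses $\Sigma$ during it. In that case $\mc E\ge H$ throughout the flight. Every jump of $X$ occurs at the end of a reactive flight.

\begin{prop}\label{empty}
For each $\delta>0$ there is $\Lambda$ such that the following holds for small $\ep$.
\begin{enumerate}
\item Given $q(0)\in\mc W_i$, with probability at least $1-\delta$ the state is empty at some grid time in $[0,\Lambda T]$.
\item Every reactive flight, outside a family of frequency at most $\delta f$, is followed by a grid time $t$ with three properties. No crossing occurs between the end of the flight and $t$. The state $Z_t$ is empty. A particle of speed at least $c_1s_1$ leaves $\mc O$ during $[t-\Lambda T,t]$.
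\end{enumerate}
\end{prop}

The difficulty is that a collision can almost stop a particle inside $\mc O$. We bound the time that each particle spends in $\mc O$ by a function of its initial line.

\begin{proof}
We work under $\pi$ or under $\PP(\,\cdot\,|\,q\in\mc W_i)$. In both cases the initial gas is obtained from a Poisson process $\Pi$ of intensity $\gamma$, independent of $(q,p)$, by deleting the points inside $\mc B(q)$. Fix $\delta'>0$. Steps 1 and 2 use the scaled variables and do not involve $\ep$.

\smallskip\noindent\emph{Step 1: choice of $\Lambda$.}
Suppose that a line meets $\mc O$ during the interval $(t_-,t_+)$. If it meets $\mc B(z_j)$, let $w_j$ be the modulus of the tangential component of $w$ at its entry point into $\mc B(z_j)$. Otherwise put $w_j=\infty$. Assign to the line the \emph{busy interval}
\[
\Big[\,t_-\,,\ t_++1+\sum_j4R/w_j\,\Big]\,.
\]
The entries into $\mc B(z_j)$ have intensity $\rho M_1(w)|w\cdot\nn|\,dt\,dS\,dw$ on $\{w\cdot\nn<0\}$. The tangential velocity is two-dimensional, so $1/w_j$ is integrable over the entries in a unit of time. Thus the number of busy intervals meeting $[0,1]$ is a Poisson variable of finite mean, and it vanishes with positive probability.

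The lines of $\Pi$ that meet $\mc O$ form a process that is ergodic under time shifts. Hence there are almost surely arbitrarily late unit intervals meeting no busy interval. Choose $\Lambda$ so that the following holds with probability at least $1-\delta'$. Some line that is outside $\mc O$ at time $0$ reaches $\{|y|<R_0\}$ at a time $t_*>0$, and some closed unit interval in $(t_*,\Lambda]$ meets no busy interval. On this event a collision occurs before $t_*$.

Call a line, or the particle that starts on it, \emph{relevant} if the line meets $\mc O$ during $[0,\Lambda]$. No other particle can collide in this interval.

\smallskip\noindent\emph{Step 2: geometry near the minima.}
For small $e_0>0$, let $U_j=\{q\in\mc W_j:\Phi\le h_j+2e_0\}$. Almost every line has the following property for all $j$, once $e_0$ is small enough.
\begin{itemize}
\item[(G)] If a point $y$ of the line lies on $\partial\mc B(q')$ for some $q'\in U_j$, then $w_j<\infty$, and there is $x$ in the interior of $\bigcap_{q\in U_j}\mc B(q)$ with $w\cdot(y-x)>\frac12w_j|y-x|$.
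\end{itemize}
Indeed, if the line misses $\mc B(z_j)$, there is no such $y$ for small $e_0$. Otherwise we may assume that it crosses $\partial\mc B(z_j)$ transversally and that $w_j>0$. As $e_0\to0$, the possible points $y$ approach the entry and exit points. It therefore suffices to find an interior point $x$ of $\mc B(z_j)$ for each of these two. For the exit point, take $x$ on the line. For the entry point, take $x$ close to it, with $y-x$ almost parallel to the tangential component of $w$.

There are finitely many relevant lines. We can thus fix $e_0<\min_j(H-h_j)/2$ so that all of them satisfy (G) with probability at least $1-\delta'$.

\smallskip\noindent\emph{Step 3: energy bounds.}
Return to unscaled variables. Let $E_0$ be the total initial kinetic energy of the relevant particles. Their number and $E_0/\ep$ have moments bounded uniformly in $\ep$. With high probability, $E_0\le L\ep$ and all their initial speeds are at most $c_1s_2$. With high probability we also have $\mc E(0)\le H+L\ep$ under $\pi$, and $\mc E(0)\le h_i+L\ep$ under $\PP(\,\cdot\,|\,q\in\mc W_i)$.

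By conservation of energy, $m|v|^2/2\le\mc E(0)-\min\Phi+E_0$ for all relevant particles on $[0,\Lambda T]$. Lemma \ref{mono}(2) then shows that two quantities have expectations bounded uniformly in $\ep$. They are the total size $\mc I$ of the jumps of $p$ on $[0,\Lambda T]$, and the integral $\mc K$ over $[0,\Lambda T]$ of the kinetic energy of the gas in $\mc O$.

\smallskip\noindent\emph{Step 4: first collisions.}
Call a time $t$ \emph{cold} if, for some $j$, we have $q(t)\in\mc W_j$ and the following sum is at most $h_j+e_0$ just before $t$: the energy $\mc E$, plus the kinetic energy of those particles in $\mc O$ that have collided during $[0,t)$. We claim that, with high probability, no particle has its first collision in $[0,\Lambda T]$ in one of these situations:
\begin{enumerate}
\item[(a)] $(q,p)\in\mc A(r_k)$ and $b\cdot p\le s_k$, for $k=1$ or $k=2$;
\item[(b)] the time is not cold, and $(q,p)$ is within $C_0r_2$ of some $(z_j,0)$.
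\end{enumerate}
Up to the first collision of a given particle, the system evolves as if that particle were absent. By the Mecke formula \cite[Theorem 4.1]{LP}, the expected number of such particles is therefore at most the expected $\gamma$-measure of the lines that enter the moving body in situation (a) or (b).

For (a), this tends to zero by Lemma \ref{weak} and Step 3. In (b), the gas in $\mc O$ has kinetic energy at least $e_0/2$. So (b) holds for a total time at most $2\mc K/e_0$, during which lines enter the body at a rate at most $Cr_2$. This proves the claim.

\smallskip\noindent\emph{Step 5: conclusion.}
Work on the intersection of the events above, which has probability at least $1-3\delta'$. Under $\pi$, let $\tau$ be the first collision time after $0$, and suppose that $(q,p)(\tau-)\in\mc A(r_1)$. Since (a) is excluded, Lemma \ref{mono}(3) shows that the particle hit at $\tau$ keeps a speed at least $c_1s_1$. Conservation of energy gives
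\begin{equation}\label{drop}
\mc E\le H+2L\ep-mc_1^2s_1^2/2\le H-L^3\ep\qquad\text{on }(\tau,\Lambda T]\,.
\end{equation}
On this interval there is no crossing, and $(q,p)$ stays farther than $C_0r_2$ from every $(\sigma,0)$. Under $\PP(\,\cdot\,|\,q\in\mc W_i)$, all times in $[0,\Lambda T]$ are cold.

We check that during $[0,\Lambda T]$ each particle is in $\mc O$ only within its busy interval. This is clear if it does not collide. Otherwise its first collision occurs at a time $t\le t_+T$.

If $t$ is not cold, then \eqref{drop} and Step 4 give $b\cdot p>s_2$. The particle leaves within time $R/(c_1s_2)\le T$.

If $t$ is cold, then $\mc E\le h_j+e_0+E_0$ on $[t,\Lambda T]$, so $q$ stays in $U_j$. By (G) and Lemma \ref{mono}(1), $|y-x|$ grows on this interval at a rate at least $\sqrt\ep\,w_j/2$. The particle thus cannot remain in $\mc O$ for more than $4RT/w_j$.

By Step 1, the ball $\mc O$ is empty on a closed interval of length $T$, which follows the first collision and lies in $[0,\Lambda T]$. Such an interval contains a grid time, wherever the origin of the grid is placed. This proves (1).

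For (2), each reactive flight contains a crossing. The crossings at which our event fails have frequency at most $3\delta'f_\Sigma\le C\delta'f$. The reactive flights that end outside $\mc A(r_1)$ have frequency $o(f)$ by Lemma \ref{laplace}(3). It remains to take $\delta'$ small.
\end{proof}

\section{Construction of Regeneration Times}\label{s5}

\subsection{Preliminaries}

Divide the empty states into three classes. The \emph{low} states are those in one of the sets
\[
\mc C_i=\{q\in\mc W_i,\ \mc E\le h_i+L^3\ep\}\,.
\]
The \emph{high} states are those with $\mc E\ge H-L^3\ep$. The others are \emph{intermediate}. The trajectory of the isolated molecule from an intermediate state stays in $\mc A(r_2)$. Call a step \emph{quiet} if $\mc E<H$ throughout it.

\begin{lem}\label{doeblin}
There are probability measures $\nu_i=\nu_i^\ep$ on the empty states, and a number $\beta_\ep\ge e^{-CL^4}$, such that for almost every $x\in\mc C_i$,
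\begin{equation}\label{minor}
\PP\big([0,T]\text{ is quiet},\ Z_T\in\cdot\ \big|\ Z_0=x\big)\;\ge\;\beta_\ep\,\nu_i\,.
\end{equation}
\end{lem}

\begin{proof}
Let $U(t)$ be the linearization of the isolated flow at $(z_i,0)$. By (B2), there are $d$ points of $\partial\mc B(z_i)$ whose vectors $b$ form a basis of $\R^d$. For small $t>0$, the corresponding vectors $(0,b)$ and $U(t)(0,b)$ form a basis of $\R^{2d}$. After a small perturbation of the times, we obtain $0<t_1<\dots<t_{2d}<1$ and directions $\omega_k\in S^2$, with vectors $b_k$, such that the vectors $\xi_k=U(1-t_k)(0,b_k)$ form a basis.

Put $u=L^2\sqrt\ep$ and fix a small $\delta>0$. We prescribe $2d$ collisions. The $k$th has a time within $\delta$ of $T/2+t_k$, a direction within $\delta$ of $\omega_k$, a tangential velocity of modulus at most $u$, and an impulse $J=mu\zeta_k$ with $\zeta_k\in(1,2)$. These data determine the path of the molecule. By \eqref{coll}, the incoming and outgoing normal velocities of the $k$th particle must be
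\[
b\cdot p-\tfrac12(1+m|b|^2)u\zeta_k\qquad\text{and}\qquad b\cdot p+\tfrac12(1-m|b|^2)u\zeta_k\,.
\]

We verify that no other collision occurs. The quantity $\sqrt{2(\mc E-h_i)}$ is initially $o(u)$, and each collision increases it by at most $2mub_*$. So the path is quiet, and (B3) gives $b_*|p|\le0.21u$ throughout. The incoming normal velocity is then at most $-0.29u$, and the outgoing one is at least $0.26u$. At a time $s$ before or after its collision, the particle is thus at least $0.26us$ beyond the tangent plane at the collision point. The convex body extends at most $0.21us$ beyond this plane, because its support function changes at a rate at most $b_*|p|$. So each particle collides exactly once. Since $R/u=o(T)$, it enters and leaves $\mc O$ within the step.

Given the earlier collisions, the data of the $k$th collision parametrize its incoming line injectively. In these coordinates $\gamma=\rho M_\ep(v)\,|b\cdot p-v\cdot\nn|\,dt\,dS\,dv$. All speeds are at most $Cu$, and the number of lines entering $\mc O$ in a step is Poisson with a fixed mean. Hence the event that the input during the step consists of exactly $2d$ such lines has a density at least $e^{-CL^4}$ with respect to the uniform distribution of the data.

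Fix all the data except $\zeta$. On $(1,2)^{2d}$, the map
\[
\zeta\mapsto u^{-1}\big[(q,p)(T/2+1)-(z_i,0)\big]
\]
is within $O(\delta)+o(1)$, in $C^1$, of the isomorphism $\zeta\mapsto-m\sum_k\zeta_k\xi_k$. This is uniform in $x$ and in the fixed data. For small $\delta$ and $\ep$, the map has bounded Jacobian and its image contains a fixed ball $B$. We obtain \eqref{minor} by taking for $\nu_i$ the uniform law on $(z_i,0)+uB$, transported by the isolated flow from time $T/2+1$ to time $T$.
\end{proof}

We now apply the splitting construction of \cite{AN,Nu}. Attach independent uniform variables on $[0,1]$ to the steps. A step is \emph{marked with type $i$} if it starts at some $x\in\mc C_i$, is quiet, and its uniform variable is below the density of $\beta_\ep\nu_i$ with respect to the left side of \eqref{minor}, evaluated at its final state. The end of such a step is a \emph{regeneration} of type $i$. The marks do not affect the dynamics.

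Given the history up to its beginning, a step that starts in $\mc C_i$ is marked with probability $\beta_\ep$. Given that history and the mark, the process after the step has the law $\PP_i$ of the process started from $\nu_i$. Moreover, $X=i$ throughout the step.

\subsection{Regeneration between crossings}

\begin{theorem}\label{regen}
\begin{enumerate}
\item The reactive flights that are not followed by a regeneration before the next crossing have frequency $o(f)$.
\item For each $\delta>0$,
\[
\PP\big(X_0=i,\ \text{no regeneration in }(0,\delta\theta_i]\big)=o(\theta_if)\,.
\]
\end{enumerate}
\end{theorem}

To prove this we measure time by the \emph{returns}, that is, the grid times at which $Z$ is empty. Let $\PP^0=\PP(\,\cdot\,|\,Z_0\text{ is empty})$. By (B1), the conditioning event has a fixed positive probability and is independent of $(q,p)$. The measure $\PP^0$ is invariant under the shift to the next return. So the states $x_0,x_1,\dots$ at successive returns all have density $g_\ep$.

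We use Kac's formula in the following form. Let $F\ge0$ be a function of the path during one step. Then the $\PP^0$-mean of the sum of $F$ over the steps before the $N$th return is at most $CN\,\EE F$.

\begin{lem}\label{cool}
For small $\ep$ and all $n$,
\[
\PP^0(x_0,\dots,x_{n-1}\text{ are all intermediate})\le2e^{-cn}\,.
\]
\end{lem}

\begin{proof}
Let $\chi_k=1$ if the step that starts at the $k$th return ends in an empty state, and a particle of speed at least $c_1s_2$ leaves $\mc O$ during it. Otherwise let $\chi_k=0$. We estimate $\chi_k$ first given the past and then given the future.

Suppose that $x_k$ is intermediate. Consider the lines that enter $\mc O$ in the first half of the step, meet $\{|y|<R_0\}$, and have speed between $4R\sqrt\ep$ and $8R\sqrt\ep$. Their $\gamma$-measure is a positive constant. Each of them meets the body of the isolated molecule in the first three quarters of the step. By Lemma \ref{weak} with $\mc I=0$, all but a set of measure $o(1)$ first meet it at a point where $b\cdot p>s_2$. If one such line is the only input during the step, then $\chi_k=1$ by Lemma \ref{mono}(3). Thus, given the past, $\chi_k=1$ with probability at least some $c_0>0$. By Azuma's inequality,
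\[
\PP^0\Big(x_0,\dots,x_{n-1}\text{ are intermediate},\ \sum_{k<n}\chi_k\le c_0n/2\Big)\le e^{-cn}\,.
\]

On the other hand, $\chi_{-1}=1$ requires an output line of speed at least $c_1s_2$ during $[-T,0]$. This event has probability $o(1)$, since $s_2/\sqrt\ep\to\infty$. By Lemma \ref{basic}(2), it is independent of $Z_0$ and the later input, which determine $\chi_0,\chi_1,\dots$. By stationarity,
\[
\PP^0(\chi_k=1\,|\,\chi_{k+1},\chi_{k+2},\dots)\le c_0/4\,.
\]
Azuma's inequality in reversed time gives $\PP^0(\sum_{k<n}\chi_k>c_0n/2)\le e^{-cn}$. Adding the two bounds proves the lemma.
\end{proof}

\begin{lem}\label{bad}
Let $N=\lceil e^{L^5}\rceil$. Let $\mc F$ be the event that, between time $0$ and the $N$th return, there is a crossing or there is no regeneration. Then $\PP^0(\mc F)\le e^{CL^5}f$.
\end{lem}

\begin{proof}
By Kac's formula, a crossing has probability at most $CNTf$. By Lemma \ref{laplace}(1), the probability that one of $x_0,\dots,x_{N-1}$ is high is at most $Ne^{CL^3}f$. Let $n=\lceil\ep^{-2}\rceil$. By Lemma \ref{cool}, the probability that $n$ consecutive ones are intermediate is at most $2Ne^{-cn}$.

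Outside the last two events, at least $\lfloor N/n\rfloor$ of these states are low. The probability that the first $\lfloor N/n\rfloor$ steps starting from low states are all unmarked is at most $(1-\beta_\ep)^{\lfloor N/n\rfloor}$. This bound and $2Ne^{-cn}$ are both $o(f)$, since $f\ge e^{-C/\ep}$.
\end{proof}

The bound in Lemma \ref{bad} is larger than $f$, so by itself it says nothing about a typical reaction. The ejected particle supplies the missing factor.

\begin{proof}[Proof of Theorem \ref{regen}]
(1) Fix $\delta>0$, and take $\Lambda$ from Proposition \ref{empty}. Consider a reactive flight that has a grid time $t$ as in part (2) of that proposition, but is not followed by a regeneration before the next crossing. Distinct flights give distinct times $t$. At such a time $Z_t$ is empty, the event $\mc F$ shifted by $t$ occurs, and the output during $[t-\Lambda T,t]$ contains a line of speed at least $c_1s_1$.

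For a fixed grid time, the last event has probability at most $C\Lambda e^{-cs_1^2/\ep}$. By Lemma \ref{basic}(2), it is independent of the other two. These flights therefore have frequency at most
\[
C\Lambda\exp\big(-c\,\ep^{-\alpha/(20d)}+CL^5\big)\,f=o(f)\,.
\]
The flights excluded in Proposition \ref{empty} have frequency at most $\delta f$, and $\delta$ is arbitrary.

(2) By Lemma \ref{laplace}(1), we may replace $\{X_0=i\}$ by $\{q(0)\in\mc W_i\}$. By Proposition \ref{empty}(1), outside an arbitrarily small fraction of this event there is an empty grid time in $[0,\Lambda T]$. A crossing in $[0,\Lambda T]$ has probability at most $C\Lambda Tf=o(\theta_if)$. By stationarity and a union bound over these grid times, it suffices to prove
\[
\PP^0\big(q(0)\in\Omega_i,\ \text{no regeneration in }(0,\delta\theta_i/2]\big)=o(\theta_if)\,.
\]
We have $\PP^0(\mc F)=o(\theta_if)$. Outside $\mc F$, the event above forces $q$ to spend a time at least $\delta\theta_i/2$ in $\Omega_i$ before the $N$th return. By Kac's formula and Markov's inequality, this has probability at most $CNT\,\PP(q\in\Omega_i)/(\delta\theta_i)=o(\theta_if)$.
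\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

Under $\pi$, let $\mc N$ be the number of crossings in the flight that contains time $0$. Counting each flight once gives
\begin{equation}\label{flight}
\varphi_{i,j}=f_\Sigma\int\frac{\mathbf 1\{\text{the flight starts in }\Omega_i\text{ and ends in }\Omega_j\}}{\mc N}\,d\pi\,.
\end{equation}
By Lemma \ref{laplace}, $r^\ep_{i,j}=(1+o(1))\,\varphi_{i,j}/(\mu_if)$ and $\varphi_{i,0}=o(f)$.

\begin{proof}[Proof of part (1)]
Condition $\pi$ on crossing $\Sigma_\sigma$ from $\Omega_i$ to $\Omega_j$, and orient $e_\sigma$ towards $\Omega_j$. Let $\hat q(t)$ be the trajectory of the isolated molecule, and put $x=(\hat q-\sigma)\cdot e_\sigma$. By Lemma \ref{laplace}(2), we have $\mc E\le H+A\ep$ and $\dot x(0)\ge\sqrt\ep/A$, outside an event whose probability is small when the constant $A$ is large.

Fix a small $\delta_0>0$, depending only on $\Phi$ and $\mc B$. While $|\hat q-\sigma|\le\delta_0$, the energy bound gives $|\hat q-\sigma|^2\le C(x^2+A\ep)$. Hence $\ddot x\ge\ell^2x-CA\ep$ as long as also $x\ge0$, where $\ell^2=\lambda_\sigma/2$. For small $\ep$ it follows that
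\[
x(t)\ge\frac{\sqrt\ep}{A\ell}\sinh\ell t-\frac{CA\ep}{\ell^2}(\cosh\ell t-1)\ge\frac{\sqrt\ep}{2A\ell}\sinh\ell t\,.
\]
So $\hat q$ reaches the sphere $|q-\sigma|=\delta_0$ at a time $t^+=O(L)$, and stays in $\Omega_j$ until then. In the same way it reaches this sphere through $\Omega_i$ at a negative time $t^-=O(L)$.

Let $c$ be the minimum of $|\mc B(q)\setminus\mc B(\sigma)|$ over all saddles $\sigma$ and all $q$ with $|q-\sigma|=\delta_0$. By (B2), the map $q\mapsto\varrho(q,\cdot)$ has injective derivative at $\sigma$. So these two convex bodies differ when $\delta_0$ is small. They have equal volume, and hence $c>0$.

Let $F^\pm$ be the event that the line of some gas particle lies in $\mc B(\hat q(t^\pm))$ at time $t^\pm$. Since $L\sqrt\ep\to0$, each of the corresponding sets of lines has measure at least $c\rho-o(1)$. Two sets of measures $a$ and $a'$ are both occupied with probability at least $(1-e^{-a})(1-e^{-a'})$. On $F^+\cap F^-$ the flight is contained in $[t^-,t^+]$. It then goes from $\Omega_i$ to $\Omega_j$ and has $\mc N=1$. Together with \eqref{flight} and Lemma \ref{laplace}(2), this proves the lower bound.

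The same argument gives $\pi(\mc N\ge2)\le2e^{-c\rho}+o(1)$. A flight from $\Omega_i$ to $\Omega_j$ with $\mc N=1$ crosses some $\Sigma_\sigma$, $\sigma\in\mc S_{i,j}$, in that direction. Therefore
\[
\varphi_{i,j}\le f\Big(\sum_{\sigma\in\mc S_{i,j}}\kappa_\sigma+4e^{-c\rho}\sum_\sigma\kappa_\sigma+o(1)\Big)\,,
\]
which is the upper bound.
\end{proof}

\begin{proof}[Proof of part (2)]
We use a renewal argument of the classical kind \cite{Ke}. Let $\Gamma_i$ be the frequency of regenerations of type $i$. Under $\PP_i$, let $\tau$ be the first positive time that is a regeneration or a jump of $X$. We claim that, for $j\ne i$ and $\delta>0$,
\begin{align}
\Gamma_i\,\PP_i(X_\tau=j)&=\varphi_{i,j}+o(f)\,,\label{r1}\\
\Gamma_i\,\EE_i[\tau;\ \tau>\delta\theta_i]&=o(\theta_if)\,,\label{r2}\\
\Gamma_i\,\EE_i[\tau]&=(\mu_i+o(1))\,\theta_if\,.\label{r3}
\end{align}

The left side of \eqref{r1} is the frequency of the sojourns of $X$ in $i$ that contain a regeneration and end with a jump to $j$. By Theorem \ref{regen}(1), the sojourns with no regeneration have frequency $o(f)$. This proves \eqref{r1}.

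Next, cut the time axis into \emph{pieces} at all jumps and regenerations. Call a piece \emph{initial} if it begins with a jump. Suppose that a piece with $X=i$ is longer than $\delta\theta_i$. Then no grid time in its first half is followed by a regeneration within time $\delta\theta_i/2$. By Theorem \ref{regen}(2), such pieces cover a fraction $o(\theta_if)$ of the time axis. This proves \eqref{r2}.

Initial pieces have frequency at most $f_\Sigma\le Cf$. Those with $X=i$ therefore cover a fraction at most $C\delta\theta_if+o(\theta_if)$, for every $\delta>0$. The other pieces with $X=i$ cover the fraction $\Gamma_i\EE_i[\tau]$. Since $\PP(X_0=i)=(\mu_i+o(1))\theta_if$, we obtain \eqref{r3}.

For $z>0$, put $a_j=\EE_i[e^{-z\tau/\theta_i};\,X_\tau=j]$. The process $X$ does not jump during a marked step, and the process after that step is independent of the history before it. Summing over the regenerations that precede the first jump gives
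\[
\EE_i\big[e^{-zS_0/\theta_i};\ X^{(1)}=j\big]=\frac{a_j}{1-a_i}\,.
\]
By \eqref{r1} and \eqref{r2}, $\Gamma_ia_j/f\to\mu_i\bar r_{i,j}$ for $j\ne i$, where $\bar r_{i,0}=0$. By \eqref{r2} and \eqref{r3}, $\Gamma_i\EE_i[1-e^{-z\tau/\theta_i}]/f\to\mu_iz$. Since $1-a_i=\EE_i[1-e^{-z\tau/\theta_i}]+\sum_{l\ne i}a_l$, we conclude that
\begin{equation}\label{lap}
\EE_i\big[e^{-zS_0/\theta_i};\ X^{(1)}=j\big]\longrightarrow\frac{\bar r_{i,j}}{z+\sum_{l\ne i}\bar r_{i,l}}\,.
\end{equation}
Each well has a saddle on its boundary, so $\sum_l\bar r_{i,l}>0$ by part (1). Thus \eqref{lap} is the assertion for the first jump under $\PP_i$.

To iterate, call an initial piece with $X=j\ge1$ \emph{defective} if it ends with a jump or is longer than $\delta\theta_j$. The estimates above show that defective pieces have frequency $o(f)$. The sojourns in $i$ that contain a regeneration have frequency at least $cf$, by \eqref{r1} and part (1). From the first regeneration of such a sojourn, the future has law $\PP_i$. Hence, under $\PP_i$, the piece that follows the first jump is defective with probability $o(1)$. With high probability, the process therefore regenerates in its new state $j$ within time $\delta\theta_j$ and before its next jump. It then has law $\PP_j$, independently of $S_0$. As $\delta$ is arbitrary, \eqref{lap} and induction give the convergence under $\PP_i$.

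Finally, consider the initial law in the statement. With high probability $X_0=i$, and by Theorem \ref{regen}(2) a regeneration occurs in $(0,\delta\theta_i]$. A crossing in this interval has probability at most $C\delta\theta_if/\PP(q\in\mc W_i)\le C\delta$. The density $u^\ep$ depends only on $Z_0$, so it does not affect the law after the regeneration. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of part (3)]
Under $\pi$, the variable $(\mc E-H)/\ep$ is tight in $(0,\infty)$. Outside an event of small probability, the isolated molecule therefore has period $O(L)$, and it runs through both wells up to an error $o(1)$. During any fixed number of periods the gas particles move by $o(1)$. The sets $A_1$ and $A_2$ have boundaries of measure zero. With high probability, the flight is thus determined as follows by the positions of the particles at time $0$.

If both $A_1$ and $A_2$ contain a particle, then $\mc N=1$ and the flight goes from one well to the other. If only $A_k$ contains a particle, then the flight starts and ends in $\Omega_k$, and contributes nothing to \eqref{flight}. If neither does, then $\mc N\to\infty$ in probability, and the contribution is $o(f)$. Hence $\varphi_{i,j}/(\kappa_\sigma f)$ tends to the probability that both sets are occupied. This is the stated factor.
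\end{proof}

\begin{proof}[Proof of Corollary \ref{kin}]
By part (1), it suffices to consider sequences along which $r^\ep$ converges. Decompose the initial law according to the wells, and apply part (2). This shows that the law of $X_{\theta t}$ differs from $\alpha^\ep(t)$ by $o(1)$. The law of the system at time $\theta t$ is bounded by a constant multiple of $\PP$. Hence $q(\theta t)-z_{X_{\theta t}}\to0$ in probability.
\end{proof}

\section*{Appendix: Proof of Lemma \ref{basic}}

First place the molecule and finitely many particles in a large torus. This system is a billiard with a potential in the domain $\{y_k\notin\mc B(q)\text{ for all }k\}$, and \eqref{coll} is reflection in the metric of the kinetic energy. The usual argument for billiards applies \cite[Chapter 6]{CFS}. The collision map preserves the flux measure on the boundary, which is finite on sets of bounded energy. Tangential and simultaneous collisions have flux measure zero. By Poincar\'e recurrence, the sum of the flight times diverges along almost every infinite orbit of the collision map. So the flow is defined almost everywhere. It preserves Liouville measure and energy, and hence the grand canonical Gibbs measure.

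Only finitely many lines of the infinite gas meet a given ball during a bounded time interval. The infinite system and the system on the torus can therefore be coupled to agree in that ball during that interval, with probability tending to one as the torus grows. This proves (1).

Near a hypersurface transversal to the flow, the invariant measure is the product of its flux measure and time. Applying this to $\{q\in\Sigma\}$ and to the collision boundary gives (3).

At time $0$, the particles outside $\mc O$ fall into three disjoint classes. Their lines met $\mc O$ in the past, will meet it in the future, or never meet it. The first two classes are the output and the input. They are Poisson processes, independent of each other and of $Z_0$. The past of $Z$ is a function of $Z_0$ and the output, and its future is a function of $Z_0$ and the input. This proves (2) at time $0$, and stationarity gives it at all times. \qed

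\begin{thebibliography}{99}

\bibitem{AV} G. Ariel, E. Vanden-Eijnden, Testing transition state theory on Kac-Zwanzig model, \emph{J. Stat. Phys.} 126 (2007).

\bibitem{AN} K. B. Athreya, P. Ney, A new approach to the limit theory of recurrent Markov chains, \emph{Trans. Amer. Math. Soc.} 245 (1978).

\bibitem{BL} N. Barashkov, P. Laarne, Eyring-Kramers law for the hyperbolic $\phi^4$ model, arXiv:2410.03495.

\bibitem{BEGK} A. Bovier, M. Eckhoff, V. Gayrard, M. Klein, Metastability in reversible diffusion processes I, \emph{J. Eur. Math. Soc.} 6 (2004).

\bibitem{CFS} I. P. Cornfeld, S. V. Fomin, Ya. G. Sinai, \emph{Ergodic Theory}, Springer, 1982.

\bibitem{DGL} D. D\"urr, S. Goldstein, J. L. Lebowitz, A mechanical model of Brownian motion, \emph{Comm. Math. Phys.} 78 (1981).

\bibitem{ET} L. C. Evans, P. Tabrizian, Asymptotics for scaled Kramers-Smoluchowski equations, \emph{SIAM J. Math. Anal.} 48 (2016).

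\bibitem{E} H. Eyring, The activated complex in chemical reactions, \emph{J. Chem. Phys.} 3 (1935).

\bibitem{GLR} S. Goldstein, J. L. Lebowitz, K. Ravishankar, Approach to equilibrium in models of a system in contact with a heat bath, \emph{J. Stat. Phys.} 43 (1986).

\bibitem{HTB} P. H\"anggi, P. Talkner, M. Borkovec, Reaction-rate theory: fifty years after Kramers, \emph{Rev. Mod. Phys.} 62 (1990).

\bibitem{HHS} F. H\'erau, M. Hitrik, J. Sj\"ostrand, Tunnel effect and symmetries for Kramers-Fokker-Planck type operators, \emph{J. Inst. Math. Jussieu} 10 (2011).

\bibitem{H} R. Holley, The motion of a heavy particle in an infinite one dimensional gas of hard spheres, \emph{Z. Wahrsch. Verw. Gebiete} 17 (1971).

\bibitem{Ke} J. Keilson, \emph{Markov Chain Models: Rarity and Exponentiality}, Springer, 1979.

\bibitem{K} H. A. Kramers, Brownian motion in a field of force and the diffusion model of chemical reactions, \emph{Physica} 7 (1940).

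\bibitem{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{LRS} S. Lee, M. Ramil, I. Seo, Eyring-Kramers law for the underdamped Langevin process, preprint, 2025.

\bibitem{NV} K. A. Newhall, E. Vanden-Eijnden, Metastability of the nonlinear wave equation: insights from transition state theory, \emph{J. Nonlinear Sci.} 27 (2017).

\bibitem{N} T. Normand, Metastability results for a class of linear Boltzmann equations, arXiv:2206.04492.

\bibitem{Nu} E. Nummelin, A splitting technique for Harris recurrent Markov chains, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).

\bibitem{PSV} M. A. Peletier, G. Savar\'e, M. Veneroni, From diffusion to reaction via $\Gamma$-convergence, \emph{SIAM J. Math. Anal.} 42 (2010).

\bibitem{ST} I. Seo, P. Tabrizian, Asymptotics for scaled Kramers-Smoluchowski equations in several dimensions with general potentials, arXiv:1808.09108.

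\bibitem{TV} F. A. Tal, E. Vanden-Eijnden, Transition state theory and dynamical corrections in ergodic systems, \emph{Nonlinearity} 19 (2006).

\bibitem{NG} \emph{The Eyring-Kramers formula for non-Gibbsian diffusions in a double-well potential}, arXiv:2612.22087.

\end{thebibliography}

\end{document}
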